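\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{Hughes}{Hughes' Conjecture}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\br}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Norm elements, groups of derived length three and a conjecture of Hughes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime, $G$ a finite $p$-group and $H_p(G)$ the subgroup generated by the elements $x$
with $x^p\neq1$.

Hughes' conjecture: if $H_p(G)$ is nontrivial, then its index is at most $p$.

Hogan and Kappe proved the conjecture for metabelian groups in 1969. We show that it fails in
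derived length three, for all but finitely many primes. The counterexamples are split extensions of
an abelian group by a metabelian group of exponent $p$ whose nilpotency class does not depend on
$p$. They are constructed from the area moments of lattice paths in the plane.
\end{abstract}

\section{Introduction.}

Let $p$ be a prime and $G$ a group. The Hughes subgroup $H_p(G)$ is generated by the elements $x$
with $x^p\neq 1$, so every element outside it has order $p$. How small can this subgroup be without
being trivial? Index $p$ is easy to arrange: let $\zeta$ be a primitive $p$-th root of unity, and
take $V=\ZZ[\zeta]/(p^2)$ and $G=V\rtimes\langle\zeta\rangle$. Then $H_p(G)=V$. In 1957 Hughes
asked whether this is the extreme case.

\begin{Hughes}[\cite{H2}]
If $H_p(G)\neq 1$, then $[G:H_p(G)]\leq p$.
\end{Hughes}

\noindent
{\it Remarks.}
\begin{enumerate}
\item The conjecture is true for $p=2$ \cite{H1}, for $p=3$ \cite{SS}, and for finite groups which
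are not $p$-groups \cite{HT}.

\item It is false in general. Wall \cite{W1} and Khukhro \cite{K} gave counterexamples for
$p=5,7,11$, and Havas and Vaughan-Lee \cite{HVL} for $p=13,17,19$. These are tied to identities in
the Lie rings of groups of exponent $p$ (see \cite{W2}), and each prime requires its own
calculation. Counterexamples are expected for every $p\geq5$ \cite{HVL}, but we know of no published
one with $p>19$.
\end{enumerate}

For finite $p$-groups there are two classical sufficient conditions, valid for every prime.

\begin{theorem}[Hogan and Kappe \cite{HK}]\label{ThHK}
Hughes' conjecture holds for finite metabelian $p$-groups.
\end{theorem}

\begin{theorem}[Macdonald \cite{M}]\label{ThM}
Hughes' conjecture holds for finite $p$-groups of class at most $2p-2$.
\end{theorem}

The range covered by Theorem~\ref{ThM} grows with $p$, and one may ask whether the same is true of
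Theorem~\ref{ThHK}. Does the conjecture hold in derived length three, at least when $p$ is large?
We show that it does not. In fact one group shows that both theorems are best possible.

\begin{theorem}\label{ThMain}
For all but finitely many primes $p$ there is a finite $p$-group $G$ of derived length three such
that $H_p(G)\neq1$ and $[G:H_p(G)]=p^2$. The group $G$ is generated by three elements, and has
exponent $p^2$ and class $2p-1$.
\end{theorem}

\begin{corollary}\label{CorMain}
Let $p$ be a sufficiently large prime. Hughes' conjecture holds for all finite $p$-groups of
derived length at most $d$ if and only if $d\leq2$.
\end{corollary}

We do not compute the finite set of excluded primes, so these statements decide nothing for any
particular small prime.

Theorem~\ref{ThMain} comes from a statement about group rings. For a group element $x$ put
$$N_x=1+x+\dots+x^{p-1}.$$
If $P$ has exponent $p$ and $V$ is a $P$-module, then $(vx)^p=N_xv$ in $V\rtimes P$. So we look for
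a module which is killed by most of the norm elements $N_x$ but not by $p$. There is no such module
for the elementary abelian group $\langle a,b\rangle$ of order $p^2$, since the norms of its $p+1$
subgroups of order $p$ add up to $p+N_aN_b$. This obstruction disappears in a metabelian cover of
bounded class. Let $P(c,p)$ be the free group of rank two in the variety of metabelian groups of
class at most $c$ and exponent $p$. It is finite, and its commutator subgroup has index $p^2$.

\begin{theorem}\label{ThNorm}
There is an integer $c$ such that the following holds for all but finitely many primes $p$. If
$P=P(c,p)$, then $p$ does not belong to the ideal of $\ZZ P$ generated by the elements $N_x$,
$x\in P\setminus P'$.
\end{theorem}

The idea of the proof is to remove the prime from the problem. Modulo $p$, the sum of a polynomial
of degree at most $p-1$ over $0,1,\dots,p-1$ depends only on its coefficient of degree $p-1$. We
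therefore study functions $\psi$ on a free group through the leading coefficient of
$n\mapsto\psi(gx^n)$. Leading coefficients multiply, so finitely many functions, constructed once
over $\QQ$, serve for almost all primes. Their existence is Theorem~\ref{ThAdm}.

Section~2 sets up the terminology and passes from such functions to modules. In section~3 we build
the functions out of moments of lattice paths and prove the theorems above, assuming one lemma on a
subring of a polynomial ring. That lemma is proved in section~4.

\section{Terminology and Reductions.}

Throughout, $\Gamma$ is the free group on $a,b$, and $\Delta$ is the augmentation ideal of
$\ZZ\Gamma$. The image of $g\in\Gamma$ in $\Gamma/\Gamma'=\ZZ^2$ is written $\bar g$. For
$X,Y\in\RR^2$ let $\br XY$ be the determinant of the pair $(X,Y)$.

The group $\Gamma$ acts on functions on $\Gamma$ by $(h\phi)(g)=\phi(gh)$. We say that $\phi$ has
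\emph{weight at most} $e$ if $\Delta^{e+1}\phi=0$. Three facts about rational valued functions will
be used.
\begin{enumerate}
\item Weights add under multiplication. This follows by induction from
$$(h-1)(\phi\psi)=((h-1)\phi)\cdot h\psi+\phi\cdot(h-1)\psi .$$
In particular a polynomial of degree $e$ in $\bar g$ has weight at most $e$.
\item A function of weight at most $e$ is fixed by $\gamma_{e+1}(\Gamma)$, because
$\gamma_{e+1}(\Gamma)\subseteq1+\Delta^{e+1}$.
\item If $\phi$ has finite weight, then $\phi(gx^n)$, $n\geq0$, is a polynomial in $n$. Indeed
$x^n=\sum_i\binom ni(x-1)^i$.
\end{enumerate}

\begin{definition}\label{DAdm}
A function $\psi:\Gamma\to\QQ$ is admissible of degree $k$ if

$A1)$ $\psi$ is fixed by $\Gamma''$, has weight at most $2k$, and its values have a common
denominator;

$A2)$ for all $g,x\in\Gamma$ with $\bar x\neq0$,
$$\psi(gx^n)=\br{\bar g}{\bar x}^k\,n^k+(\text{terms of lower degree in }n).$$
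\end{definition}

The product of admissible functions of degrees $k$ and $l$ is admissible of degree $k+l$. The force
of $A2)$ is that the coefficient of $n^k$ depends on $\bar g$ and $\bar x$ alone.

\begin{proposition}\label{PMod}
Let $p$ be a prime and $1\leq c<p$. Suppose that $\psi$ is admissible of degree $p-1$, takes values
in the local ring $\ZZ_{(p)}$, and is fixed by $\gamma_{c+1}(\Gamma)$. Put $P=P(c,p)$. Then there is
a cyclic $(\ZZ/p^2)P$-module $V$ such that $pV\neq0$, $\Delta^{2p-1}V=0$, and for all $v\in V$
\begin{equation}\label{ENorm}
N_xv=0\quad(x\in P\setminus P'),\qquad\qquad N_xv=pv\quad(x\in P').
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi(g)=1$ if $\bar g\in p\ZZ^2$ and $\chi(g)=0$ otherwise. Define
$$f=1-p\chi+p\psi:\ \Gamma\longrightarrow\ZZ/p^2,$$
and let $V$ be the $\ZZ\Gamma$-module generated by $f$. The function $pf$ is the constant $p$, so
$pV\neq0$.

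Fix $g,x\in\Gamma$ with $\bar x\neq0$ and write $\omega=\br{\bar g}{\bar x}$. The polynomial
$\psi(gx^n)$ has degree at most $p-1$. Interpolation at $n=0,\dots,p-1$ shows that its coefficients
lie in $\ZZ_{(p)}$. Modulo $p$, the sum $\sum_{n=0}^{p-1}n^j$ is $0$ for $0\leq j<p-1$ and is $-1$
for $j=p-1$. Hence
$$(N_xf)(g)=p\Big(1-\sum_{n=0}^{p-1}\chi(gx^n)-\omega^{p-1}\Big).$$

Suppose $\bar x\notin p\ZZ^2$. The points $\bar g+n\bar x$ form a line in $(\ZZ/p)^2$, and this line
contains the origin exactly when $p$ divides $\omega$. So the sum in the bracket is congruent to
$1-\omega^{p-1}$, and $N_xf=0$. Suppose instead $0\neq\bar x\in p\ZZ^2$. Then the sum is $0$ or $p$,
and $p$ divides $\omega$, so $N_xf=pf$. As $N_xh=hN_{h^{-1}xh}$, both conclusions hold with $f$
replaced by any element of $V$.

In particular $a^p-1=(a-1)N_a$ and $b^p-1$ kill $V$. The normal subgroups $\Gamma''$ and
$\gamma_{c+1}(\Gamma)$ fix $f$, so they act trivially on $V$. Thus the image of $\Gamma$ in
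$\mathrm{Aut}(V)$ is a finite metabelian $p$-group of class at most $c<p$, generated by elements of
order dividing $p$. A $p$-group of class less than $p$ is regular, and a regular group with such
generators has exponent dividing $p$ \cite[III.10]{Hu}. Therefore $V$ is a $P$-module. Every element
of $P$ is the image of some $x$ with $\bar x\neq0$, since we may multiply by $a^p$. This gives
(\ref{ENorm}).

Finally, $\Delta^{2p-1}$ kills $\psi$ by $A1)$. Modulo $p$ it also kills $\chi$, which is congruent
to the polynomial $(1-\bar g_1^{\,p-1})(1-\bar g_2^{\,p-1})$ in the coordinates of $\bar g$. So
$\Delta^{2p-1}f=0$, and hence $\Delta^{2p-1}V=0$.
\end{proof}

We will also need a criterion for a subalgebra of $B[u]$ to contain the high powers of $u$. Its
proof is the usual argument with the conductor. For $E\in B[u]$ write
$$DE=\frac{E(u)-E(u')}{u-u'}\in B[u,u'].$$

\begin{lemma}\label{LCond}
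Let $B$ be a commutative ring and $S$ a $B$-subalgebra of $R=B[u]$ over which $u$ is integral.
Suppose that the ideal $\mathfrak a$ of $B[u,u']$ generated by the $DE$, $E\in S$, contains a power
of $u$. Then $u^j\in S$ for all large $j$.
\end{lemma}

\begin{proof}
The conductor $\mathfrak c=\{s\in S:sR\subseteq S\}$ is an ideal of $R$ contained in $S$. It is
enough to show that $u$ lies in its radical. So let $\mathfrak q$ be a prime ideal of $R$ with
$u\notin\mathfrak q$. Let $K$ be its residue field and $\mathfrak p=\mathfrak q\cap S$. We have
$$R\otimes_SR=B[u,u']/(u-u')\mathfrak a,$$
and $\mathfrak a$ generates the unit ideal of $K[u']$. Hence $K\otimes_SR=K$. It follows that
$R_{\mathfrak p}/\mathfrak pR_{\mathfrak p}$ is one-dimensional over the residue field of
$\mathfrak p$, and so is spanned by $1$. Since $R$ is a finitely generated $S$-module, Nakayama's
lemma gives $(R/S)_{\mathfrak p}=0$, and some $s\in S\setminus\mathfrak p$ kills $R/S$. Thus
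$\mathfrak c\not\subseteq\mathfrak q$, as required.
\end{proof}

\section{Moments of lattice paths.}

\begin{theorem}\label{ThAdm}
There are admissible functions of every sufficiently large even degree.
\end{theorem}

We use the familiar description of the free metabelian group by paths in the square lattice (see
\cite{DLS}). A word $g\in\Gamma$ traces a path in $\RR^2$ from $0$ to $\bar g$, with $a$ and $b$ as
the two unit steps. Let $\gamma_g$ be the translate of this path which runs from $-\bar g/2$ to
$\bar g/2$. For a homogeneous polynomial $q$ of degree $e$ on $\RR^2$ put
$$\Lambda_g(q)=-\frac1{2(e+2)}\int_{\gamma_g}q(X)\,\br X{dX},$$
and extend $\Lambda_g$ linearly. Up to a constant factor, this is the integral of $q$ over the
signed region between the path and its chord.

\begin{lemma}\label{LMom}
If $q$ is homogeneous of degree $e$ with rational coefficients, then $g\mapsto\Lambda_g(q)$ is fixed
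by $\Gamma''$, has weight at most $e+2$, and takes rational values with a common denominator.
\end{lemma}

\begin{proof}
Let $\eta$ be a $1$-form whose coefficients are rational polynomials of degree at most $i$. Let
$\phi(g)$ be its integral along the path of $g$ starting at $0$. The integrals of $\eta$ over the
edges of the lattice have a common denominator, so the values of $\phi$ do too.

The difference $\phi(gh)-\phi(g)$ is the integral of $\eta$ over the path of $h$ translated by
$\bar g$. For fixed $h$ this is a polynomial of degree at most $i$ in $\bar g$, so $\phi$ has weight
at most $i+1$. The map which sends $h\in\Gamma'$ to its path, viewed as a $1$-cycle, is a
homomorphism to an abelian group. Hence the difference vanishes for $h\in\Gamma''$.

Now translate by $-\bar g/2$ and expand. This expresses $\Lambda_g(q)$ as a sum of such functions
$\phi$, each multiplied by a rational polynomial of degree at most $e+1-i$ in $\bar g$.
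\end{proof}

We combine the moments as in the symbolic method for invariants of binary forms \cite{GY}. Given
$g$, let $z$ be the linear form $z(X)=\br{\bar g/2}X$. A \emph{bracket monomial} in the vector
variables $X_1,\dots,X_r$ is a product $F$ of $A$ factors of the form $z(X_i)$ and $C$ factors of
the form $\br{X_i}{X_j}$. Its \emph{height} is $k=A+C+r$. Let $\phi_F(g)$ be the number obtained by
applying $\Lambda_g$ to $F$ in each of the $r$ variables.

In the standard coordinates, $\phi_F$ is a sum of products of a polynomial of degree $A$ in $\bar g$
and $r$ moments whose degrees add up to $A+2C$. By Lemma~\ref{LMom} its weight is at most
$A+(A+2C)+2r=2k$, and it satisfies $A1)$.

There is a more convenient system of coordinates when $\bar g\neq0$. Choose any linear form $t$ with
$t(\bar g/2)=1$. Then $\br XY=t(X)z(Y)-z(X)t(Y)$. Hence $\phi_F(g)$ is a polynomial in the numbers
$$I_{ij}=\Lambda_g(t^iz^j),$$
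with integer coefficients which depend only on $F$. Each factor of $F$ has degree one in $z$, so
this polynomial is homogeneous of degree $k$ when $I_{ij}$ is given degree $j+1$. Since $z$ vanishes
at both ends of $\gamma_g$, integration by parts gives
\begin{equation}\label{EI}
I_{ij}=\frac1{2(j+1)}\int_{\gamma_g}t^iz^{j+1}\,dt .
\end{equation}

Next we find the leading terms of these numbers along a coset. Grade the polynomial ring
$\QQ[w,m_1,m_2,\dots]$ by $\deg w=1$ and $\deg m_j=j$, and put $m_0=1$. Let $T(s)=\sinh(s)/s$, with
$i$-th derivative $T^{(i)}$. Define $J_{ij}$, homogeneous of degree $j+1$, by
\begin{equation}\label{EJ}
J_{ij}=j!\cdot\Big(\text{coefficient of $s^{j+1}$ in }\
\frac{T^{(i)}(ws)}{T(ws)}\sum_{l\geq0}m_l\frac{s^l}{l!}\Big).
\end{equation}
Let $\widehat F$ be the result of substituting $J_{ij}$ for $I_{ij}$ in the polynomial expressing
$\phi_F$. It is homogeneous of degree $k$.

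\begin{lemma}\label{LLead}
Let $g,x\in\Gamma$ with $\bar x\neq0$, and put $w=\br{\bar g}{\bar x}/4$. There are real numbers
$m_1,m_2,\dots$, depending on $g$ and $x$, such that for every bracket monomial $F$ of height $k$
$$\phi_F(gx^n)=\widehat F(w,m_1,m_2,\dots)\,n^k+(\text{terms of lower degree in }n).$$
\end{lemma}

\begin{proof}
Fix a linear form $\ell$ with $\ell(\bar x)=1$ and put $d=(\bar g+n\bar x)/2$. For the element
$gx^n$, with $n$ large, we have $z=\br d{\cdot\,}$ and we may take $t=\ell/\ell(d)$. As
$\phi_F(gx^n)$ is a polynomial in $n$, it suffices to prove that $n^{-j-1}I_{ij}$ tends to
$J_{ij}(w,m_1,m_2,\dots)$.

The path of $gx^n$ consists of the path of $g$ followed by $n$ copies of the path of $x$. On the
first part $t$ and $z/n$ are bounded and $dt=O(1/n)$, so this part does not affect the limit. A
point on the copy numbered $h$, where $0\leq h<n$, has the form $-d+\bar g+h\bar x+Y$, with $Y$ on
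the path of $x$ starting at $0$. Put
$$\tau=-1+\frac{2h}n,\qquad y=\tfrac12\br{\bar x}Y-w .$$
At this point, uniformly in $h$ and $Y$,
$$t=\tau+O(1/n),\qquad \frac zn=y+w\tau+O(1/n),\qquad dt=\Big(\frac2n+O(1/n^2)\Big)d\ell .$$
For a function $\theta$ on the path of $x$ let $\mathcal E\theta=\int\theta\,d\ell$, so that
$\mathcal E1=1$. By (\ref{EI}), the sum over $h$ is a Riemann sum, and
$$\lim_{n\to\infty}n^{-j-1}I_{ij}=\frac{M_{i,j+1}}{j+1},\qquad\text{where}\quad
M_{il}=\frac12\int_{-1}^1\tau^i\,\mathcal E(y+w\tau)^l\,d\tau .$$
Since $T^{(i)}(s)=\frac12\int_{-1}^1\tau^ie^{s\tau}d\tau$, we have
$$\sum_{l\geq0}M_{il}\frac{s^l}{l!}=T^{(i)}(ws)\cdot\mathcal Ee^{sy}.$$
Set $m_l=M_{0l}$. Eliminating $\mathcal Ee^{sy}$ by means of the case $i=0$ gives
$M_{i,j+1}/(j+1)=J_{ij}$.
\end{proof}

Let $\cL$ be the $\QQ$-span of all the $\widehat F$. Bracket monomials in disjoint sets of variables
can be multiplied, so $\cL$ is a graded subalgebra of $\QQ[w,m_1,m_2,\dots]$. The parameters $m_j$
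record the shape of the path of $x$. The essential point is that they can be eliminated.

\begin{lemma}\label{LKey}
$w^k\in\cL$ for every sufficiently large even $k$.
\end{lemma}

This is proved in section~4. We first deduce the theorems from it.

\begin{proof}[Proof of Theorem~\ref{ThAdm}.]
Write $(4w)^k=\sum c_F\widehat F$, with rational $c_F$ and all $F$ of height $k$. Then
$\sum c_F\phi_F$ satisfies $A1)$, and it satisfies $A2)$ by Lemma~\ref{LLead}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThNorm}.]
Choose an even $k_0>0$ such that Theorem~\ref{ThAdm} applies to all even $k\geq k_0$. Fix an
admissible function $\psi_k$ for each even $k$ with $k_0\leq k<2k_0$, and put $c=4k_0$. Each $\psi_k$
has weight at most $c$, so it is fixed by $\gamma_{c+1}(\Gamma)$.

Let $p>c$ be a prime which does not divide a common denominator of the values of these finitely many
functions. Then $p-1$ is a sum of even numbers from the interval $[k_0,2k_0)$. The corresponding
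product of the $\psi_k$ satisfies the hypotheses of Proposition~\ref{PMod}. The resulting module $V$
is killed by every $N_x$ with $x\notin P'$, but not by $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThMain}.]
Take $p$, $P$ and $V$ as in the previous proof, and put $G=V\rtimes P$. This is a finite $p$-group
of derived length at most three. It is generated by three elements because $V$ is a cyclic module.
For $v\in V$ and $x\in P$ we have $(vx)^p=N_xv$. By (\ref{ENorm}), $G$ has exponent $p^2$, and
$$(vx)^p\neq1\iff x\in P'\ \text{ and }\ pv\neq0 .$$
The elements $v$ with $pv\neq0$ form the complement of a proper subgroup of $V$, so they generate
$V$. Hence $H_p(G)=VP'$, which is nontrivial and has index $p^2$.

Moreover $\gamma_{2p}(G)=(\Delta^{2p-1}V)\,\gamma_{2p}(P)=1$. By Theorems~\ref{ThHK} and \ref{ThM},
the derived length is exactly three and the class is exactly $2p-1$.
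\end{proof}

\section{The algebra of leading terms.}

We begin with a supply of elements of $\cL$. Insert the expansions
$$\frac{T'}T=\frac s3-\frac{s^3}{45}+\frac{2s^5}{945}-\cdots,\qquad
\frac{T''}T=\frac13+\frac{2s^2}{45}-\frac{4s^4}{945}+\cdots,\qquad
\frac{T'''}T=\frac s5+\cdots$$
in (\ref{EJ}). We get
\begin{align*}
J_{0j}&=\tfrac1{j+1}m_{j+1},& J_{10}&=\tfrac13w,\qquad J_{30}=\tfrac15w,\\
J_{12}&=\tfrac13m_2w-\tfrac2{45}w^3,& J_{14}&=\tfrac13m_4w-\tfrac4{15}m_2w^3+\tfrac{16}{315}w^5,\\
J_{21}&=\tfrac16m_2+\tfrac2{45}w^2,& J_{23}&=\tfrac1{12}m_4+\tfrac2{15}m_2w^2-\tfrac8{315}w^4 .
\end{align*}
The monomials $z(X)^j$ show that every $m_j$ lies in $\cL$.

Now take $F=z(X)^i\br X{Y_1}\cdots\br X{Y_j}$. Each variable $Y_l$ contributes the factor
$J_{01}t-J_{10}z=\frac16(3m_2t-2wz)$. So $6^j\widehat F$ is obtained by expanding
$z^i(3m_2t-2wz)^j$ and replacing each $t^\alpha z^\beta$ by $J_{\alpha\beta}$. Write $u=w^2$. The
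pairs $(i,j)=(2,1),(0,3),(4,1),(1,2),(3,2)$ give, in this order,
\begin{align*}
O_1&=\big(m_2^2-\tfrac12m_4\big)w-\tfrac2{15}m_2w^3,\\
O_2&=-\tfrac{18}5m_2^3w+\big(\tfrac{48}5m_2^2-2m_4\big)w^3-\tfrac85m_2w^5,\\
O_3&=\big(m_2m_4-\tfrac13m_6\big)w-\tfrac45m_2^2w^3+\tfrac{16}{105}m_2w^5,\\
E_1&=\tfrac32m_2^3+\big(m_4-\tfrac{18}5m_2^2\big)u+\tfrac8{15}m_2u^2,\\
E_2&=\tfrac34m_2^2m_4+\big(\tfrac65m_2^3-4m_2m_4+\tfrac23m_6\big)u
      +\tfrac{104}{35}m_2^2u^2-\tfrac{64}{105}m_2u^3 .
\end{align*}
The monomials $z(X)z(Y)\br XY^2$ and $z(X)z(Y)^3\br XY^2$ give
$$E_3=2J_{21}J_{03}-2J_{12}^2,\qquad E_4=J_{21}J_{05}-2J_{12}J_{14}+J_{03}J_{23}.$$

Put $B=\QQ[m_2,m_4,m_6]$ and $S=\cL\cap B[u]$. Then $S$ is a $B$-algebra containing
$E_1,\dots,E_4$ and all the products $O_iO_j$. The elements $E_3$ and $E_4$ are homogeneous, and as
polynomials in $u$ they have leading terms
\begin{equation}\label{ETop}
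-\tfrac8{2025}u^3\qquad\text{and}\qquad\tfrac{64}{14175}u^4 .
\end{equation}
In particular $u$ is integral over $S$.

\begin{proposition}\label{PZero}
If $(m_2,m_4,m_6,u,u')$ is a complex point at which $DE=0$ for all $E\in S$, then $u=u'=0$.
\end{proposition}

\begin{proof}
Choose square roots $w,w'$ of $u,u'$. For an odd polynomial $O\in B[w]$, both
$$\partial O=\frac{O(w)-O(w')}{w-w'}\qquad\text{and}\qquad\partial^*O=\frac{O(w)+O(w')}{w+w'}$$
are polynomials in $w,w'$, and there is an identity
$$2D(O_iO_j)=\partial O_i\,\partial^*O_j+\partial^*O_i\,\partial O_j .$$
At our point the left side vanishes for all $i,j$. So the symmetric product of the two vectors
$(\partial O_i)_i$ and $(\partial^*O_i)_i$ is zero, and one of them must be zero. Changing the sign
of $w'$ exchanges them. We may therefore assume
$$\partial O_1=\partial O_2=\partial O_3=0 .$$
Put $\sigma=w^2+w'^2$ and $\rho=ww'$. Then
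\begin{gather*}
\partial w=1,\qquad\partial w^3=\sigma+\rho,\qquad\partial w^5=\sigma^2+\sigma\rho-\rho^2,\\
Du=1,\qquad Du^2=\sigma,\qquad Du^3=\sigma^2-\rho^2,\qquad Du^4=\sigma(\sigma^2-2\rho^2).
\end{gather*}

Suppose $m_2\neq0$. The equations $\partial O_i=0$ and $DE_i=0$ are homogeneous, so we may rescale
and assume $m_2=1$. Then $\partial O_1=0$ and $DE_1=0$ read
$$m_4=2-\tfrac4{15}(\sigma+\rho),\qquad m_4=\tfrac{18}5-\tfrac8{15}\sigma .$$
Hence $\sigma=6+\rho$ and $m_4=\frac25-\frac8{15}\rho$. It follows that
$$\partial w^3=6+2\rho,\qquad\partial w^5=36+18\rho+\rho^2,\qquad Du^3=36+12\rho .$$
Substituting, we find
\begin{align*}
\partial O_2&=-\tfrac{18}5+\big(\tfrac{44}5+\tfrac{16}{15}\rho\big)(6+2\rho)
              -\tfrac85(36+18\rho+\rho^2)\\
            &=\tfrac2{15}(2\rho-21)(2\rho+3).
\end{align*}
So $\rho=21/2$ or $\rho=-3/2$. In $DE_2+2\,\partial O_3$ the variable $m_6$ cancels, and
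\begin{align*}
DE_2+2\,\partial O_3&=\tfrac65-2m_4+\tfrac{104}{35}(6+\rho)-\tfrac{64}{105}(36+12\rho)\\
 &\qquad-\tfrac85(6+2\rho)+\tfrac{32}{105}(36+18\rho+\rho^2)\\
 &=\tfrac2{105}(16\rho^2-52\rho-123).
\end{align*}
The last bracket equals $1095$ at $\rho=21/2$ and $-9$ at $\rho=-3/2$. This is a contradiction.

Thus $m_2=0$. Now $\partial O_1=0$ gives $m_4=0$, and $\partial O_3=0$ gives $m_6=0$. The polynomials
$E_3$ and $E_4$ then reduce to the terms (\ref{ETop}). So $\sigma^2=\rho^2$ and
$\sigma(\sigma^2-2\rho^2)=0$. This forces $\sigma=\rho=0$, that is $u=u'=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LKey}.]
By Proposition~\ref{PZero} and the Nullstellensatz, the ideal of $B[u,u']$ generated by the $DE$,
$E\in S$, contains a power of $u$. Since $u$ is integral over $S$, Lemma~\ref{LCond} shows that
$w^{2j}=u^j\in S\subseteq\cL$ for all large $j$.
\end{proof}

\noindent
{\it Final Remark.}~~The integer $c$ and the excluded primes are determined by the finitely many
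functions $\psi_k$, which we obtained from the Nullstellensatz and have not written down. Also, the
construction gives index exactly $p^2$. It does not decide whether the index of a nontrivial Hughes
subgroup of a finite $p$-group is bounded in terms of $p$.

\end{document}
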